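\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\SSM}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\pv}{\mathop{\rm pv}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Nonuniqueness for the Thin Film equation]{Hele-Shaw threads at the point of breakup:\\ Nonuniqueness for the Thin Film equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that solutions of the Thin Film equation $\p_th+(hh''')'=0$, the lubrication limit of Hele-Shaw flow, are not determined by their initial values. There are periodic data of any prescribed finite smoothness, with a single nondegenerate zero, from which a continuum of solutions emanates. All these solutions are smooth and strictly positive for $t>0$, and each of them is a limit of Hele-Shaw flows. The proof uses weighted energy estimates to reduce the motion of a thin neck to an ordinary differential equation which is not Lipschitz continuous.
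\end{abstract}
\maketitle

\section{Introduction and main result}

A reduced model for a moving boundary problem should approximate the full problem, and it should predict the motion from the initial state. For lubrication models, both requirements become delicate when the thickness of the liquid vanishes somewhere. This is also the situation of greatest physical interest, as it occurs whenever a thread breaks or two drops meet.

For 2D Hele-Shaw flow driven by surface tension, the reduced model is the Thin Film equation
\begin{equation}\label{thf}
\p_th+(hh''')'=0\qquad\text{on }\SSM:=\RR/2\pi\mathbb{Z}.
\end{equation}
It describes the limit $\eps\downarrow0$ of the scaled problem
\begin{equation}\label{hs}
\left\{\begin{array}{rcll}
\eps^2u_{x_1x_1}+u_{x_2x_2}&=&0&\text{for }|x_2|<h_\eps(x_1,t),\\
u&=&-h_\eps''\,(1+\eps^2h_\eps'^2)^{-3/2}&\text{for }|x_2|=h_\eps(x_1,t),\\
\p_th_\eps&=&h_\eps'u_{x_1}-\eps^{-2}u_{x_2}&\text{for }x_2=h_\eps(x_1,t)
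\end{array}\right.
\end{equation}
for a thread of aspect ratio $\eps$ with pressure $u$. Matioc and Prokert \cite{MP} justified this limit, to all orders in $\eps$, for strictly positive thickness. Giacomelli and Otto \cite{GO} admit vanishing thickness. Their variational argument shows that Hele-Shaw flows are close to \emph{some} solution of the Thin Film equation. Drops with a prescribed nonzero contact angle are treated in \cite{KM}. To obtain a result as definite as that of \cite{MP} for all nonnegative data, one would need a class of solutions of \eqref{thf} in which the initial value problem is uniquely solvable.

Whether there is such a class is a long-standing question. Nonnegative weak solutions were constructed by Bernis and Friedman \cite{BF}. They are not unique, because the weak formulation does not fix the contact angle \cite{BBD}. The entropy estimates of \cite{BBD,BP} enforce a zero contact angle, and the resulting \emph{strong} or \emph{entropy} solutions are the usual candidates for a uniqueness theorem. Uniqueness has been proved in classes of regular solutions near the steady state $x_+^2$ \cite{GKO,John} or near the source-type solution \cite{Gnann,Seis}, and for a Dirac mass as initial value \cite{MMT}.

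We show here that uniqueness fails. It fails even among solutions which are classical and strictly positive for all $t>0$, so that no condition on contact lines, entropy or energy can restore it. We know of no earlier example of this kind.

The reason can be seen from a formal calculation. In the moving coordinate $y=x+36t$, equation \eqref{thf} reads
\begin{equation}\label{mov}
\p_th+\big(h(h'''+36)\big)'=0,
\end{equation}
and $y^2-6y^3$ is a steady state near $y=0$. It represents two bodies of liquid which touch at a point and travel together. Suppose that they are joined by a thin neck, $h\approx d(t)+y^2$, and that $h''$ differs by a small amount $F(t)$ between the two sides. The flux $J$ is nearly constant across the neck, so
\[F\approx\int\frac{J\,dy}{d+y^2}=\frac{\pi J}{\sqrt d}.\]
This flux takes liquid from the left and delivers it to the right. For an even profile, the two effects on $d$ would cancel. The cubic term makes the left side more mobile than the right, and liquid accumulates at the neck. We will find that this contributes $3J$ to $\dot d$. If $p(t)$ denotes the height that the neck would have without the flux, then
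\begin{equation}\label{ode}
\dot d=\dot p+\tfrac3\pi F\sqrt d.
\end{equation}
The functions $F$ and $p$ can be prescribed through high order terms in the expansion of the initial value at $y=0$. For $F=\frac{4\pi}3kt^{k-1}$ and $p=-(1-\eta^2)t^{2k}$ with $0<\eta<1$, equation \eqref{ode} has the two positive solutions
\[d=(1\pm\eta)^2t^{2k}\]
with $d(0)=0$, and a continuum of solutions between them.

The description of a thin neck by a nearly constant flux comes from the formal and numerical studies of breakup in \cite{CDG,DGKZ,ABB}. Rigorous results on breakup can be found in \cite{CENV} and, for sublinear mobilities, in \cite{Rup}. These papers deal with necks that close, whereas ours open.

For positive data we rely on the following known facts.

\begin{theorem}\label{thm1}
Let $s\ge12$ be an integer and let $h(0)\in H^s(\SSM)$ be strictly positive.
\begin{itemize}
\item[\rm(i)] Equation \eqref{thf} has a unique maximal positive solution
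\[h\in C([0,T_*),H^s(\SSM))\cap C^1([0,T_*),H^{s-4}(\SSM)).\]
It depends continuously on $h(0)$. If $T_*<\infty$, then $\liminf_{t\uparrow T_*}\min h(t)=0$.
\item[\rm(ii)] For $0<t_0<T<T_*$, every derivative of $h$ is bounded on $\SSM\times[t_0,T]$ in terms of $t_0$, $T$, $\|h(0)\|_{H^1}$ and a positive lower bound for $h$ on $\SSM\times[t_0/2,T]$.
\item[\rm(iii)] There is an absolute constant $s_*$ with the following property. If $s\ge s_*$ and $T<T_*$, then for all small $\eps$ problem \eqref{hs} with $h_\eps(0)=h(0)$ has a unique classical solution on $[0,T]$, and $h_\eps\to h$ in $C([0,T],H^{10}(\SSM))$ as $\eps\downarrow0$.
\end{itemize}
\end{theorem}

Parts (i) and (ii) follow from standard parabolic theory \cite{Lun} and the H\"older estimate of \cite{BF}. Part (iii) is contained in \cite[Theorem 1.2]{MP}.

Our main result shows that these statements cannot be extended to the boundary of the cone of positive functions.

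\begin{theorem}\label{thm2}
Let $s\in\NN$. Every $h^\circ\in H^1(\SSM)$ with $\min h^\circ=0$ can be approximated in $H^1(\SSM)$ by functions $h^*\in H^s(\SSM)\cap C^2(\SSM)$ with the following properties. The function $h^*$ is nonnegative and has exactly one zero, at which $(h^*)''>0$. Moreover, there are $T>0$, an interval $I$ of positive length, and functions
\[h^\sigma\in C([0,T],H^1(\SSM))\cap C^\infty(\SSM\times(0,T]),\qquad\sigma\in I,\]
such that for all $\sigma\in I$
\begin{itemize}
\item[\rm(i)] $h^\sigma(0)=h^*$, and $h^\sigma$ is a strictly positive solution of \eqref{thf} on $\SSM\times(0,T]$;
\item[\rm(ii)] $h^\sigma(t)\ne h^{\tilde\sigma}(t)$ for all $\tilde\sigma\ne\sigma$ and all $t\in(0,T]$;
\item[\rm(iii)] $h^\sigma$ is the limit in $C([0,T],H^1(\SSM))$ of solutions of \eqref{thf} which are strictly positive on $\SSM\times[0,T]$ and whose initial values tend to $h^*$ in $H^s(\SSM)$;
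\item[\rm(iv)] for small $\eps$ there are strictly positive classical solutions $h_\eps$ of \eqref{hs} on $[0,T]$ such that, as $\eps\downarrow0$,
\[h_\eps(0)\to h^*\ \text{ in }H^s(\SSM),\qquad h_\eps\to h^\sigma\ \text{ in }C([0,T],H^1(\SSM)).\]
\end{itemize}
\end{theorem}

Each $h=h^\sigma$ is classical for $t>0$ and continuous in $H^1$ at $t=0$. It therefore conserves mass and satisfies the energy and entropy identities
\begin{align*}
\frac12\int_\SSM h'(t)^2+\int_0^t\!\!\int_\SSM h\,(h''')^2&=\frac12\int_\SSM\big((h^*)'\big)^2,\\
\int_\SSM h(t)\log h(t)+\int_0^t\!\!\int_\SSM(h'')^2&=\int_\SSM h^*\log h^*.
\end{align*}
For the same reason it satisfies the entropy estimates for $\int h^\alpha$, $1/2<\alpha<2$, of \cite{BBD,BP}. The first identity is the energy balance of the gradient flow formulation \cite{Otto}. By (iii) and (iv), neither approximability by positive solutions nor approximability by Hele-Shaw flows singles out one solution. Functions of one space variable give nonuniqueness for $\p_th+\mathop{\rm div}(h\nabla\Delta h)=0$ on the torus of any dimension.

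Our initial values are dense but special, and they are not of class $C^\infty$. We do not know whether they can be reached from positive data. Also, (iv) is a statement about the limit $\eps\downarrow0$ and does not assert nonuniqueness for \eqref{hs}.

The paper is organized as follows. Section \ref{sec2} contains weighted trace inequalities and the linear response of the film to a flux through the neck. In Section \ref{sec3} we construct the initial value, together with an approximate solution that realizes $F$ and $p$. Section \ref{sec4} justifies \eqref{ode} for positive solutions, uniformly in the initial height of the neck. Theorem \ref{thm2} is proved in Section \ref{sec5}.

The main obstacle is that the effect we are after is small. The flux changes $h$ by about $Jt^{1/2}$ at distance $t^{1/2}$ from the neck, but only by about $Jt$ at the neck itself. We isolate the latter contribution by a M\"obius transformation, under which $\p_y^4$ is covariant and the cubic term disappears. Energy estimates which ignore this cancellation lose a power of $t$. This power does not depend on $k$, and the loss is absorbed by taking $k$ large.

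\section{Weighted trace inequalities and a response operator}\label{sec2}

From now on we work with \eqref{mov} and represent $\SSM$ by $y\in[-\pi,\pi]$. Primes denote derivatives with respect to $y$, integrals without limits extend over $\SSM$, and $\|\cdot\|$ is the norm of $L^2(\SSM)$.

Fix an integer $k\ge12$ and set $\eta:=1/(32k)$. Given parameters
\[T>0,\qquad\mu\in(0,T^k],\qquad\beta\in[1-\eta,1+\eta],\]
we define for $t\in[0,T]$
\begin{equation}\label{par}
\begin{gathered}
\rho:=t^k+\mu,\qquad\tau:=\rho^{1/k},\qquad\omega:=y^2+\rho^2,\qquad\Lambda:=|\log\rho|,\\
F:=\tfrac{4\pi}3\dot\rho,\qquad p:=\beta^2\mu^2-(1-\eta^2)(\rho^2-\mu^2).
\end{gathered}
\end{equation}
Here $\rho$ will be the width of the neck, and $\mu$ is a regularization parameter. We also fix a smooth cutoff function $\chi$ which equals $1$ near $0$ and is supported in $(-\frac12,\frac12)$.

The constants $c,C>0$ may depend on $k$, $\chi$ and the function $f$ of Section \ref{sec3}, but never on $T$, $\mu$, $\beta$ or $t$. We write $a\asymp b$ for $cb\le a\le Cb$. The time $T$ will be decreased finitely many times, depending on these constants only. Note that $\tau$ is increasing and that
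\[t\le\tau\le2T,\qquad|\p_t^i\rho|\le C_i\rho\tau^{-i},\qquad|\p_t^i\tau|\le C_i\tau^{1-i},\qquad|\p_t^ip|\le C\rho^2\tau^{-i}.\]
For $a>0$ we have $\Lambda\le C_a\tau^{-a}$ and $\int_0^t\tau^a\,ds\le\tau^{a+1}$.

For $\lambda>0$ we introduce the time-dependent norm and seminorms
\[\|\phi\|_\omega:=\Big(\int\frac{\phi^2}\omega\Big)^{1/2},\qquad[\phi]:=\min_{a\in\RR}\|\phi-a\|_\omega,\qquad N_\lambda(\phi):=\lambda^{1/2}\|\phi''\|+\lambda^{-1/2}[\phi].\]
For $\phi\in H^2(\SSM)$, the choice $a=\phi(0)$ shows
\begin{equation}\label{poin}
[\phi]\le C\|\phi'\|_\infty\le C\|\phi''\|.
\end{equation}

\begin{lemma}\label{L:trace}
Let $\rho\le\lambda\le1$ and $\phi\in H^2(\SSM)$.
\begin{itemize}
\item[$(a)$] We have $|\phi'(0)|\le CN_\lambda(\phi)$.
\item[$(b)$] Suppose that a function $h$ and a number $d$ satisfy
\[h\ge c\,\omega,\qquad d\ge c\rho^2,\qquad\int|y|\,|h-y^2-d|\,\omega^{-2}\le C.\]
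Then
\[\Big|\int\frac{\phi-\phi(0)}h\Big|\le CN_\lambda(\phi).\]
\end{itemize}
\end{lemma}

\begin{proof}
After subtracting a constant we may assume $\|\phi\|_\omega=[\phi]$. Then $\|\phi\|_{L^2(-\lambda,\lambda)}\le2\lambda[\phi]$, and the scaled Sobolev inequality on $(-\lambda,\lambda)$ gives
\[\lambda^{-1}|\phi(0)|+|\phi'(0)|\le CN_\lambda(\phi).\]
This proves $(a)$. In $(b)$, the region $|y|>\lambda$ contributes at most $C\lambda^{-1/2}[\phi]+C\lambda^{-1}|\phi(0)|$. For $|y|<\lambda$ we use $|\phi-\phi(0)-\phi'(0)y|\le|y|^{3/2}\|\phi''\|$. This remainder contributes at most $C\lambda^{1/2}\|\phi''\|$. The linear term is controlled by $(a)$, since by symmetry
\[\Big|\int_{-\lambda}^\lambda\frac yh\Big|=\Big|\int_{-\lambda}^\lambda y\Big(\frac1h-\frac1{y^2+d}\Big)\Big|\le C.\qedhere\]
\end{proof}

Next we determine how the film responds to a given flux $J$ through the origin. This can be done explicitly for the mobility
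\[q(y):=y^2(1-y)^6=y^2-6y^3+O(y^4).\]
The function $Q$ below is a primitive of the resulting change of height, and \eqref{Q0} is the source of the factor $3$ in \eqref{ode}. We write $\pv$ for the principal value at $y=0$.

\begin{lemma}\label{L:resp}
Let $T'\le T$ and $J\in C^1([0,T'])$ with $J(0)=0$ and $|J|\le C\rho^2/\tau$. There are $Q\in C^1([0,T'],H^2(\SSM))$ and a bounded function $g$, both supported in $|y|<\frac12$, such that $Q(\cdot,0)=0$,
\begin{equation}\label{Q0}
Q_t(0,t)=-J(t),\qquad Q'(0,t)=3\int_0^tJ\,ds,
\end{equation}
and
\begin{equation}\label{Qeq}
\int Q''\phi''+\pv\int\frac{Q_t\phi}q=\int g\phi\qquad\text{for all }\phi\in H^2(\SSM)\text{ with }\phi(0)=0.
\end{equation}
Moreover,
\begin{equation}\label{Qest}
\|Q'\|_\infty+\|\omega^{1/2}Q_t\|+\|g\|\le C\rho^2\tau^{-1/2},\qquad\int_0^t\|Q_t\|_{H^2}^2\,ds\le C\int_0^t\dot J^2\,ds.
\end{equation}
\end{lemma}

\begin{proof}
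{\it Step $1$.} We first treat the mobility $y^2$ on the real line. Let
\[\Phi(y):=c_0\int_\RR\xi^{-4}e^{-1/(4\xi^2)}e^{i\xi y}\,d\xi,\]
with $c_0>0$ such that $\Phi(0)=1$. The Fourier transform $\widehat\Phi$ is a smooth even symbol of order $-4$. Hence $\Phi\in H^3(\RR)$ is even and smooth away from $0$, and all its derivatives decay rapidly at infinity. From $\p_\xi(\xi^4\widehat\Phi)=\frac12\xi\widehat\Phi$ we get $y\Phi''''=\frac12\Phi'$ in the sense of distributions. Thus $K(y,s):=\Phi(y/\sqrt s)$ satisfies
\[K_s+y^2K''''=0,\qquad\|K(\cdot,s)\|_{H^2(\RR)}\le Cs^{-3/4},\qquad0<s\le1,\]
and $K(\cdot,s)\to0$ in $L^2(\RR)$ as $s\downarrow0$. Define
\[E(y,t):=-\int_0^tJ(t-s)K(y,s)\,ds.\]
As $J(0)=0$, we have $E\in C^1([0,T'],H^2(\RR))$ and
\begin{equation}\label{Et}
E_t=-\int_0^t\dot J(t-s)K(\cdot,s)\,ds=-\int_0^tJ(t-s)K_s(\cdot,s)\,ds=-y^2E''''.
\end{equation}
The distribution $yE''''+\pv(E_t/y)$ is annihilated by multiplication with $y$, so it is a multiple of the Dirac measure $\delta_0$. It is odd because $E$ is even. Therefore
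\begin{equation}\label{Eeq}
yE''''+\pv(E_t/y)=0.
\end{equation}
Furthermore, $E(0,t)=-\int_0^tJ\,ds$ and $E'(0,t)=0$. Since $\rho^2/\tau$ is increasing, the definition of $E$ and the second integral in \eqref{Et} give
\begin{equation}\label{Eest}
|E|\le C\rho^2,\qquad|E'|\le C\rho^2\tau^{-1/2},\qquad|E_t(y,t)|\le C\frac{\rho^2}\tau\int_{|y|/\sqrt t}^\infty|\Phi'|.
\end{equation}
At a fixed positive distance from $0$, every $y$-derivative of $E$ is $O(\rho^2)$.

{\it Step $2$.} Set $Y:=y/(1-y)$ and $Q_0(y,t):=(1-y)^3E(Y,t)$ for $|y|<\frac12$. We use Bol's identity \cite{Bol},
\[\p_y^4\big((1-y)^3E(Y)\big)=(1-y)^{-5}E''''(Y).\]
It is checked by differentiation for smooth $E$ and extends to distributions by density. Principal values are invariant under smooth changes of variable, so \eqref{Eeq} becomes
\[yQ_0''''+\pv\frac{\p_tQ_0}{y(1-y)^6}=0.\]
Let $Q:=\chi Q_0$ and $g:=Q''''-\chi Q_0''''$. Then $g$ vanishes near $0$, and $|g|\le C\rho^2$. Testing the last equation with $\chi\phi/y$ gives \eqref{Qeq} for smooth $\phi$, and the general case follows by density.

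We have $Q(0,t)=E(0,t)$ and $Q'(0,t)=-3E(0,t)$, which is \eqref{Q0}. The first estimate in \eqref{Qest} follows from \eqref{Eest}, which gives in particular $\|\omega^{1/2}Q_t\|\le C\rho^2\tau^{-1}\tau^{3/4}$. The second one follows from the first integral in \eqref{Et} and Young's convolution inequality, as $s^{-3/4}$ is integrable.
\end{proof}

\section{Approximation by power series near the zero}\label{sec3}

Fix $f\in C^\infty(\SSM)$ with
\begin{equation}\label{f}
f>0\quad\text{for }y\ne0,\qquad f=y^2-6y^3\quad\text{near }y=0.
\end{equation}
We modify $f$ to obtain an approximate solution $B$ of \eqref{mov} which takes the value $p$ at the origin and whose second derivative jumps there by $F$. The function $B$ need not be positive for $t>0$.

It is convenient to work with primitives. For $y\ne0$, set
\[\cR(G):=G_t+(f+G')(f'''+36+G'''').\]
Then $\cR(G)'$ is the left hand side of \eqref{mov} for $h=f+G'$, and
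\begin{equation}\label{Rdiff}
\cR(G+D)=\cR(G)+D_t+(f+G'+D')D''''+(f'''+36+G'''')D'.
\end{equation}

\begin{lemma}\label{L:B}
For a suitable choice of $\chi$ and small $T$, there are a function $h^*\in H^{2k}(\SSM)$, independent of $T,\mu,\beta$, and a function $G\in C^\infty([0,T],H^3(\SSM))$, smooth for $y\neq0$ and up to $y=0$ from either side, with the following properties. Set
\[B:=f+G'\qquad\text{and, for }y\ne0,\qquad v:=B'''+36,\qquad r:=\cR(G)=G_t+Bv.\]
\begin{itemize}
\item[\rm(i)] We have $B'''+36=v+F\delta_0$ in the sense of distributions, and
\begin{gather}
B-p\ge cy^2,\qquad|B-p-y^2+6y^3|\le C(y^4+\rho\tau^{-1}y^2),\label{B1}\\
|B_t|\le C\omega/\tau,\qquad\|B_t\|_{H^1}\le C.\label{B2}
\end{gather}
\item[\rm(ii)] The functions $v$ and $r$ satisfy
\begin{equation}\label{B3}
\|v\|_\omega+\tau\|v_t\|_\omega\le C,\qquad\|r\|_\omega+\tau\|r_t\|_\omega\le C\rho^2\tau^{-1/2}.
\end{equation}
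\item[\rm(iii)] As $\mu\downarrow0$, $B(\cdot,0)\to h^*$ in $H^{2k}(\SSM)$, uniformly in $\beta$. Moreover, $h^*\ge f/2$ and $h^*=f+O(y^{2k})$. The norm $\|h^*-f\|_{H^1}$ can be made arbitrarily small by the choice of $\chi$.
\end{itemize}
\end{lemma}

\begin{proof}
{\it Step $1$.} We realize the jump $F$. For $\pm y\ge0$ let
\[A:=\sum_{n=2}^{4k+2}a_n^\pm(t)y^n,\qquad a_2^\pm:=1\pm F/4,\qquad a_3^\pm:=-6.\]
On either side, the coefficient of $y^n$ in $A_t+(A(A'''+36))'$ vanishes for $n=0,1$. For $2\le n\le4k$ it is
\[\dot a_n+(n+1)\sum_{\substack{i+j=n+4\\ i\ge2,\ j\ge4}}j(j-1)(j-2)\,a_ia_j.\]
For small $T$ we have $a_2\ge1/2$, so we can successively choose $a_{n+2}$ to make this expression vanish. The $a_n^\pm$ are smooth and independent of $\mu$ and $\beta$. Since $F$ is a multiple of $t^{k-1}$, induction gives $a_n^\pm=O(t^{k-\lfloor n/2\rfloor})$ for $4\le n<2k$. In particular, these coefficients vanish at $t=0$.

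Let $\cA$ be the primitive of $A-y^2+6y^3$ with $\cA(0,t)=0$. Near the origin and on either side of it, $\cR(\cA)$ is $y^{4k+2}$ times a smooth function, and $\cA(\cdot,0)$ is a polynomial divisible by $y^{2k+1}$.

{\it Step $2$.} We realize the height $p$. Let $L_0:=y$ and $L_1:=-\frac16y^3\log|y|$. Determine $L_i=y^{2i+1}(c_i\log|y|+d_i)$ recursively, so that $y^2L_{i+1}''''=-L_i$ for $y\ne0$ and all $i\ge0$. Let $\zeta$ be smooth and even, with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. Define
\[P:=p\,y+\zeta(y/\rho)\sum_{i=1}^{2k}(\p_t^ip)L_i,\qquad G_0:=\chi\,(\cA+P),\]
where $\chi$ is supported in the set on which $f=y^2-6y^3$. As $p$ is a polynomial of degree $2k$,
\begin{equation}\label{Peq}
P_t+y^2P''''=0\qquad\text{for }|y|\ge2\rho.
\end{equation}
Where $\chi=1$, \eqref{Rdiff} gives
\begin{equation}\label{RG0}
\cR(G_0)=\cR(\cA)+(P_t+y^2P'''')+(A-y^2)P''''+(A'''+36)P'+P'P''''.
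\end{equation}

Consider the inner region $|y|\le\sqrt\tau$. There $\chi=1$ and
\begin{gather*}
|\p_y^l(P-py)|\le C\Lambda\rho^2\tau^{-1}\omega^{(3-l)/2},\qquad0\le l\le4,\\
|P'|\le C\Lambda\rho^2,\qquad|A-y^2|\le C\tau^{1/2}y^2,\qquad|A'''+36|\le C|y|.
\end{gather*}
We will have $G=G_0$ in this region. By \eqref{Peq} and \eqref{RG0},
\begin{equation}\label{inner}
|v|\le C\big(|y|+\Lambda\rho^2\tau^{-1}\omega^{-1/2}\big),\qquad|r|\le C\Lambda^2\big(\rho^2\tau^{-1/2}\omega^{1/2}+\rho^4\tau^{-1}\omega^{-1/2}\big).
\end{equation}
All these bounds remain true after one differentiation in time, with an additional factor $\tau^{-1}$.

{\it Step $3$.} We improve the approximation in the outer region $\cO:=\{(y,t):|y|\ge\sqrt\tau\}$. Write $D\in\cS^a$ if
\[|\p_y^l\p_t^iD|\le C_{l,i}|y|^{a-l-2i}\quad\text{on }\cO\qquad\text{for all }l,i\ge0.\]
Because $t\le\tau\le y^2$ on $\cO$, we have
\[t\in\cS^2,\qquad\chi\,(A-y^2)\in\cS^3,\qquad\chi P\in\cS^{4k+1/2},\]
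where half a power of $|y|$ absorbs the logarithm. It follows that $f+G_0'\in\cS^2$ and $f'''+36+G_0''''\in\cS^1$. By \eqref{Peq} and \eqref{RG0}, $\cR(G_0)\in\cS^{4k-1/2}$. (Where $\chi\ne1$, this only says that all derivatives are bounded.)

If $(y,t)\in\cO$, then $(y,s)\in\cO$ for $0\le s\le t$. So we can define on $\cO$
\[G_{n+1}:=G_n-\int_0^t\cR(G_n)\,ds.\]
Suppose $\cR(G_n)\in t^n\cS^{4k-1/2-2n}$. The substitution $s=\theta t$ shows
\[G_{n+1}-G_n\in t^{n+1}\cS^{4k-1/2-2n}\subset\cS^{4k+3/2},\]
and then \eqref{Rdiff} gives $\cR(G_{n+1})\in t^{n+1}\cS^{4k-1/2-2(n+1)}$. By induction,
\[S:=G_{2k}-G_0\in\cS^{4k+3/2},\qquad S(\cdot,0)=0,\qquad\cR(G_{2k})\in t^{2k}\cS^{-1/2}.\]
Now set
\[G:=G_0+\zeta(y/\sqrt\tau)\,S.\]
For $|y|\ge2\sqrt\tau$ we have $r=\cR(G_{2k})$. For $\sqrt\tau\le|y|\le2\sqrt\tau$ we have $|y|^{4k}\asymp\rho^2$, and $r\in\cS^{4k-1/2}$ by \eqref{Rdiff}, since $\zeta(y/\sqrt\tau)\in\cS^0$. Hence
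\begin{equation}\label{outer}
|v|+\tau|v_t|\le C|y|,\qquad|r|+\tau|r_t|\le C\rho^2|y|^{-1/2}\qquad\text{on }\cO.
\end{equation}
Integrating \eqref{inner} and \eqref{outer} we find
\[\|v\|_\omega^2\le C(1+\Lambda^2\rho\tau^{-2}),\qquad\|r\|_\omega^2\le C\Lambda^4(\rho^4\tau^{-1/2}+\rho^5\tau^{-2})+C\rho^4\tau^{-1},\]
and the same bounds for $\tau v_t$ and $\tau r_t$. This proves (ii).

{\it Step $4$.} At $t=0$,
\[G=\chi\Big(\cA(\cdot,0)+\beta^2\mu^2y-(1-\eta^2)\,\zeta(y/\mu)\big(2\mu\,k!\,L_k+(2k)!\,L_{2k}\big)\Big).\]
In $H^{2k+1}$, the functions $\chi\,\zeta(\cdot/\mu)L_k$ are bounded and $\chi\,\zeta(\cdot/\mu)L_{2k}\to\chi L_{2k}$. Thus $B(\cdot,0)$ converges in $H^{2k}$ to
\[h^*:=f+\Big(\chi\big(\cA(\cdot,0)-(1-\eta^2)(2k)!\,L_{2k}\big)\Big)'.\]
The function multiplying $\chi$ is $O(|y|^{2k+1})$, with corresponding bounds for its first two derivatives. So (iii) holds if $\chi$ is obtained by rescaling a fixed cutoff function to a sufficiently small interval.

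It remains to check (i). The only singularity of $B$ is the jump $2(a_2^+-a_2^-)=F$ of $B''$. The second estimate in \eqref{B1} and the estimates \eqref{B2} follow from the bounds in Steps 2 and 3. Here we use $F\le C\rho/\tau$, the identity $P=py$ for $|y|\le\rho$, and $|p|\le Cy^4$ on $\cO$. The second estimate in \eqref{B1} implies the first one on a fixed interval $|y|\le y_0$. For $|y|\ge y_0$ we have $B-p=h^*+O(\tau)$, which is bounded from below if $T$ is small.
\end{proof}

\section{Uniform estimates for the flow through the neck}\label{sec4}

By \eqref{B1}, $B(\cdot,0)\ge\beta^2\mu^2>0$. Let $h$ be the maximal positive solution of \eqref{mov} with $h(0)=B(\cdot,0)$, and let $T_*$ be its time of existence. We define
\[d(t):=h(0,t),\qquad M(t):=G(0)-G(t)-\int_0^th(h'''+36)\,ds,\qquad e:=vM'+r.\]
Then $h=B+M'$ and $M(0)=0$, and $M$ is twice continuously differentiable in time with values in $H^2(\SSM)$. Since $G_t=r-Bv$, we have $M_t+e=-h(h'''+36-v)$. By Lemma \ref{L:B} (i), this means
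\begin{equation}\label{Meq}
\frac{M_t+e}h+M''''=-F\delta_0.
\end{equation}
In particular $M_t=-r$ at $t=0$.

Throughout this section we assume that $0<T'\le T$, $T'<T_*$, and
\begin{equation}\label{H}
|\sqrt d-\rho|\le2\eta\rho,\qquad\|M''\|+[M_t]\le\rho^{7/4}\qquad\text{on }[0,T'].
\end{equation}
All estimates are meant on $[0,T']$, with constants independent of $T'$.

We have $h=d+(B-p)+(M'-M'(0))$ and
\[|M'-M'(0)|\le|y|^{1/2}\|M''\|\le\rho^{1/4}\omega.\]
So \eqref{B1} gives, for small $T$,
\begin{equation}\label{hest}
h\asymp\omega,\qquad|h-d-y^2+6y^3|\le C(y^4+\rho\tau^{-1}y^2)+|y|^{1/2}\|M''\|.
\end{equation}

The right hand side of \eqref{Meq} is far too large to be treated as a perturbation. It is almost entirely balanced by the flux through the neck, and we remove this balance first. Define
\begin{gather*}
R:=\int\frac1h,\qquad J:=\frac FR,\qquad\langle\phi\rangle:=\frac1R\int\frac\phi h,\\
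\ell(\phi):=\int\frac{\phi-\phi(0)}h,\qquad\mm(\psi,\phi):=\int\frac{(\psi-\langle\psi\rangle)(\phi-\langle\phi\rangle)}h.
\end{gather*}
Note that $\langle\phi\rangle-\phi(0)=\ell(\phi)/R$. Testing \eqref{Meq} with $\phi-\langle\phi\rangle$ gives
\begin{equation}\label{weak}
\mm(M_t+e,\phi)+\int M''\phi''=J\,\ell(\phi),\qquad\phi\in H^2(\SSM).
\end{equation}
By \eqref{hest} and \eqref{H},
\[\int|y|\,|h-y^2-d|\,\omega^{-2}\le C\big(1+\rho\tau^{-1}\Lambda+\rho^{-3/2}\|M''\|\big)\le C,\]
so Lemma \ref{L:trace} $(b)$ applies. Altogether, for $\rho\le\lambda\le1$,
\begin{equation}\label{basic}
R\asymp\rho^{-1},\qquad0\le J\le C\rho^2/\tau,\qquad\mm(\phi,\phi)\asymp[\phi]^2,\qquad|\ell(\phi)|\le CN_\lambda(\phi).
\end{equation}
In particular $|\ell(\phi)|\le C\|\phi''\|$, by \eqref{poin}.

Our first estimate has the correct order in $\rho$ but loses powers of $\tau$.

\begin{prop}\label{P:1}
If $T$ is small and \eqref{H} holds, then
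\[\|M''\|\le C\rho^2\tau^{-1},\qquad[M_t]\le C\rho^2\tau^{-2},\qquad\int_0^t\big(\|M_t''\|^2+\dot J^2\big)\,ds\le C\rho^4\tau^{-5}.\]
\end{prop}

\begin{proof}
{\it Step $1$.} Let $U:=M_t$. For fixed arguments, the time derivatives of $\ell$ and $\mm$ are
\[\dot\ell(\phi)=-\int(\phi-\phi(0))\frac{h_t}{h^2},\qquad\dot\mm(\psi,\phi)=-\int(\psi-\langle\psi\rangle)(\phi-\langle\phi\rangle)\frac{h_t}{h^2}.\]
We differentiate \eqref{weak} in time and then put $\phi=U$. This yields
\begin{equation}\label{en}
\frac12\frac d{dt}\mm(U,U)+\|U''\|^2=\dot J\ell(U)+J\dot\ell(U)-\dot\mm\big(\tfrac12U+e,U\big)-\mm(e_t,U).
\end{equation}
Let $N:=N_\lambda(U)$ with $\lambda=\lambda_0\tau$. The number $\lambda_0\in(0,1)$ will be fixed at the end of this step, and until then the constants do not depend on it. We take $T$ so small that $\rho\le\lambda$. Then $\|U''\|\le N\rho^{-1/2}$, and Lemma \ref{L:trace} $(a)$ and \eqref{basic} give
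\[|U'|\le CN\rho^{-1/2}\omega^{1/4},\qquad|U-U(0)|+|U-\langle U\rangle|\le CN\rho^{-1/2}\omega^{3/4}.\]
We insert $h_t=B_t+U'$ into the formulas for $\dot R$, $\dot\ell$ and $\dot\mm$. The terms with $U'$ are estimated by the last two bounds. For the terms with $B_t$ we use \eqref{B2} and, in $\dot\ell$, the bound $|U-U(0)|\le C|y|\,\|U''\|$. The result is
\begin{align*}
|\dot R|&\le C\big(\rho^{-1}\tau^{-1}+N\rho^{-3}\big),\\
|\dot\ell(U)|&\le C\big(\Lambda\tau^{-1}\|U''\|+N^2\rho^{-2}\big),\\
|\dot\mm(\psi,U)|&\le C[\psi]\big(\tau^{-1}[U]+N^2\rho^{-3/2}\big).
\end{align*}
From $\dot J=\dot F/R-F\dot R/R^2$ we get
\begin{equation}\label{Jdot}
|\dot J|\le C\big(\rho^2\tau^{-2}+N\tau^{-1}\big).
\end{equation}
Moreover, by \eqref{B3} and \eqref{poin},
\begin{equation}\label{eest}
\|e\|_\omega\le C\big(\|M''\|+\rho^2\tau^{-1/2}\big),\qquad\|e_t\|_\omega\le C\big(\|U''\|+\tau^{-1}\|M''\|+\rho^2\tau^{-3/2}\big).
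\end{equation}
In particular $[\frac12U+e]\le C\rho^{3/2}$, by \eqref{H}. Using these estimates, \eqref{basic} and Young's inequality, we bound the right hand side of \eqref{en} by
\[\tfrac14\|U''\|^2+C\big(\tau^{-1}N^2+\tau^{-2}[U]^2+\|M''\|^2+\rho^4\tau^{-5}\big).\]
Since $\tau^{-1}N^2\le2\lambda_0\|U''\|^2+2\lambda_0^{-1}\tau^{-2}[U]^2$, we can fix $\lambda_0$ so that
\begin{equation}\label{en1}
\frac d{dt}\mm(U,U)+\|U''\|^2\le C\big(\tau^{-2}[U]^2+\|M''\|^2+\rho^4\tau^{-5}\big).
\end{equation}

{\it Step $2$.} The term $\tau^{-2}[U]^2$ is too singular for Gronwall's inequality, and we absorb it by a second estimate. Let
\[\cD:=\|U''\|^2+\tau^{-2}[U]^2,\]
so that $N^2\le C\tau\cD$. Putting $\phi=U$ in \eqref{weak} and using \eqref{basic} and \eqref{eest}, we obtain
\begin{equation}\label{en2}
\frac d{dt}\|M''\|^2+c[U]^2\le C\big(\|M''\|^2+\rho^4\tau^{-1}+\rho^2\tau^{-1/2}\cD^{1/2}\big).
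\end{equation}
Multiply \eqref{en2} by $C_1\tau^{-2}$, with a large constant $C_1$, and add \eqref{en1}. As $\tau^{-2}$ is decreasing, the function $\cE:=\mm(U,U)+C_1\tau^{-2}\|M''\|^2$ satisfies
\[\dot\cE+\tfrac12\cD\le C\cE+C\rho^4\tau^{-5}.\]
At $t=0$ we have $M=0$ and $U=-r$, so $\cE\le C\rho^4\tau^{-1}$ there. We divide the differential inequality by $\tau$, use that $\tau^{-1}$ is decreasing, and apply Gronwall's inequality. This gives
\[\tau^{-1}\cE+\int_0^t\tau^{-1}\cD\,ds\le C\rho^4\tau^{-5}.\]
By \eqref{Jdot}, $\dot J^2\le C(\rho^4\tau^{-4}+\tau^{-1}\cD)$, and all three assertions follow.
\end{proof}

We can now use the cancellation of Lemma \ref{L:resp} to justify \eqref{ode}.

\begin{prop}\label{P:2}
If $T$ is small and \eqref{H} holds, then
\begin{equation}\label{neck}
\Big|d-p-4\int_0^t\dot\rho\,\sqrt d\,ds\Big|\le C\rho^2\tau^{1/4}.
\end{equation}
\end{prop}

\begin{proof}
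Set $\vartheta:=\rho^{1/2}\tau^{-1}$. This function is increasing in time, and $\vartheta\le\tau^5$ because $k\ge12$. Let $Q$ and $g$ be given by Lemma \ref{L:resp} for our function $J$, and let $z:=M-Q$.

{\it Step $1$.} We derive an equation for $z$. Let $\phi\in H^2(\SSM)$ with $\phi(0)=0$. Since $Q_t+J$ vanishes at $y=0$,
\[\mm(Q_t,\phi)=\mm(Q_t+J,\phi)=\int\frac{Q_t\phi}h+J\ell(\phi)-\frac{\ell(Q_t)\ell(\phi)}R.\]
Together with \eqref{weak} and \eqref{Qeq}, this shows
\begin{equation}\label{zeq}
\mm(z_t+e,\phi)+\int z''\phi''=\frac{\ell(Q_t)\ell(\phi)}R+\pv\int Q_t\phi\Big(\frac1q-\frac1h\Big)-\int g\phi.
\end{equation}
The first term on the right is bounded by $C\rho\|Q_t\|_{H^2}\|\phi''\|$.

For the second term let $\psi:=Q_t\phi$. This function vanishes at $0$ and for $|y|\ge\frac12$, and $\|\psi\|_{H^2}\le C\|Q_t\|_{H^2}\|\phi''\|$. On $[-\frac12,\frac12]$ we have
\[\frac1q-\frac1{q+d}=\frac d{y^2(y^2+d)}\big(1+O(|y|)\big),\qquad\psi=\psi'(0)y+O\big(|y|^{3/2}\|\psi\|_{H^2}\big).\]
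The product of the leading terms is odd and has principal value zero. Hence
\[\Big|\pv\int\psi\Big(\frac1q-\frac1{q+d}\Big)\Big|\le C\|\psi\|_{H^2}\int\frac{\rho^2}{|y|^{1/2}\omega}\le C\rho^{1/2}\|\psi\|_{H^2}.\]
On the same interval, \eqref{hest} and Proposition \ref{P:1} give
\[\Big|\frac1{q+d}-\frac1h\Big|\le C+C\,\frac{\rho y^2+\rho^2|y|^{1/2}}{\tau\,\omega^2}.\]
The integral of $|y|$ times the last fraction is at most $C\vartheta$. The right hand side of \eqref{zeq} is therefore bounded by
\[C\vartheta\|Q_t\|_{H^2}\|\phi''\|+C\int\big(|Q_t|+|g|\big)|\phi|.\]
As $\phi(0)=0$, we have $|\langle\phi\rangle|=|\ell(\phi)|/R\le C\rho\|\phi''\|$, and so
\[\|\phi\|_\omega\le C[\phi]+C\rho^{1/2}\|\phi''\|.\]
With the Cauchy--Schwarz inequality and \eqref{Qest} we arrive at
\begin{equation}\label{zest}
\Big|\mm(z_t+e,\phi)+\int z''\phi''\Big|\le C\rho^2\tau^{-1/2}[\phi]+C\vartheta\big(\|Q_t\|_{H^2}+\rho^2\big)\|\phi''\|.
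\end{equation}
Neither side changes when a constant is added to $\phi$. Thus \eqref{zest} holds for all $\phi\in H^2(\SSM)$.

{\it Step $2$.} We estimate $z$. Writing $e=vz'+vQ'+r$, we get from \eqref{B3} and \eqref{Qest}
\[\|e\|_\omega\le C\big(\|z''\|+\rho^2\tau^{-1/2}\big).\]
The choice $\phi=z_t=M_t-Q_t$ in \eqref{zest} now gives
\[\frac d{dt}\|z''\|^2+c[z_t]^2\le C\|z''\|^2+C\rho^4\tau^{-1}+C\vartheta\big(\|Q_t\|_{H^2}^2+\|M_t''\|^2+\rho^4\big).\]
By \eqref{Qest} and Proposition \ref{P:1}, the integral of the last term over $[0,t]$ is at most $C\vartheta\rho^4\tau^{-5}\le C\rho^4$. Since $z(0)=0$, it follows that
\[\|z''\|^2+\int_0^t[z_t]^2\,ds\le C\rho^4.\]
The weight $1/\omega$ decreases in time, so
\[[z]\le\int_0^t[z_t]\,ds\le C\rho^2\tau^{1/2}.\]
Lemma \ref{L:trace} $(a)$ with $\lambda=\sqrt\tau$ yields $|z'(0,t)|\le C\rho^2\tau^{1/4}$. In view of $B(0,t)=p$ and \eqref{Q0},
\begin{equation}\label{dJ}
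d=p+3\int_0^tJ\,ds+O(\rho^2\tau^{1/4}).
\end{equation}

{\it Step $3$.} Finally we compute $J$. By \eqref{hest} and Proposition \ref{P:1},
\[\Big|R-\int\frac1{y^2+d}\Big|\le C\int\frac{|y|^3+\rho\tau^{-1}y^2+\rho^2\tau^{-1}|y|^{1/2}}{\omega^2}\le C\,\frac\vartheta\rho.\]
Hence $R=\pi d^{-1/2}(1+O(\vartheta))$ and
\[3J=3F/R=4\dot\rho\,\sqrt d\,\big(1+O(\vartheta)\big).\]
Inserting this into \eqref{dJ} proves \eqref{neck}.
\end{proof}

\section{Proof of the main result}\label{sec5}

Let $d_*$ be the solution of
\[\dot d_*=\dot p+4\dot\rho\sqrt{d_*}=\dot\rho\,\big(4\sqrt{d_*}-2(1-\eta^2)\rho\big),\qquad d_*(0)=\beta^2\mu^2.\]
For $\beta=1\pm\eta$ we have $d_*=\beta^2\rho^2$. Positive solutions of this equation do not cross. Therefore, for every $\beta\in[1-\eta,1+\eta]$, the solution exists on $[0,T]$ and satisfies
\begin{equation}\label{dstar}
|\sqrt{d_*}-\rho|\le\eta\rho.
\end{equation}

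\begin{prop}\label{P:3}
There is $T>0$ with the following property. For all $\mu\in(0,T^k]$ and $\beta\in[1-\eta,1+\eta]$, the solution $h$ of Section {\rm\ref{sec4}} exists on $[0,T]$, and there
\begin{equation}\label{final}
h\asymp y^2+\rho^2,\qquad\|h(t)-h(0)\|_{H^1}\le C\tau,\qquad|\sqrt d-\sqrt{d_*}|\le\tfrac12\eta\rho.
\end{equation}
\end{prop}

\begin{proof}
At $t=0$ we have $\sqrt d=\beta\rho$, $M=0$ and $[M_t]=[r]\le C\rho^2\tau^{-1/2}$. So for small $T$, the inequalities \eqref{H} hold strictly at $t=0$, and by continuity they hold on some interval $[0,T']$.

Consider any such interval. Set $\nu:=1/(4k)=8\eta$, so that $\tau^{1/4}=\rho^\nu$, and let
\[\Psi:=\max_{[0,T']}\,\rho^{-2-\nu}|d-d_*|.\]
This number is finite because $\mu>0$. By \eqref{H} and \eqref{dstar}, $\sqrt d+\sqrt{d_*}\ge2(1-2\eta)\rho$. Hence Proposition \ref{P:2} gives
\[|d-d_*|\le\frac{2\Psi}{1-2\eta}\int_0^t\dot\rho\,\rho^{1+\nu}\,ds+C\rho^{2+\nu}\le\Big(\frac{2\Psi}{(1-2\eta)(2+\nu)}+C\Big)\rho^{2+\nu}.\]
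As $(1-2\eta)(2+\nu)=2+\nu/2-\nu^2/4>2$, we conclude that $\Psi\le C$. Thus, for small $T$,
\[|\sqrt d-\sqrt{d_*}|\le C\rho\,\tau^{1/4}\le\tfrac12\eta\rho,\qquad|\sqrt d-\rho|\le\tfrac32\eta\rho.\]
By Proposition \ref{P:1} we also have, for small $T$,
\[\|M''\|+[M_t]\le C\rho^2\tau^{-2}=C\tau^{k/4-2}\rho^{7/4}\le\tfrac12\rho^{7/4}.\]
Both inequalities in \eqref{H} have been improved. By continuity they hold for all $t\le T$ with $t<T_*$. Then $h\ge c\mu^2$ for these $t$ by \eqref{hest}, and Theorem \ref{thm1} (i) shows $T_*>T$.

The first and third estimates in \eqref{final} have now been proved. The second one follows from $h=B+M'$, \eqref{B2} and $\|M''\|\le C\rho^2/\tau$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm2}}]
{\it Step $1$.} We choose the initial value. After a translation, $h^\circ(0)=0$. Mollifying $(h^\circ-1/n)_+$, we approximate $h^\circ$ in $H^1$ by smooth nonnegative functions which vanish near $0$. To these we add
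\[\chi_0(ny)(y^2-6y^3)+n^{-2}\big(1-\chi_0(ny)\big),\]
where $0\le\chi_0\le1$ is a fixed cutoff function equal to $1$ near $0$. This term tends to zero in $H^1$. So $h^\circ$ is an $H^1$-limit of functions $f$ satisfying \eqref{f}.

Fix such an $f$ and an integer $k\ge12$ with $2k\ge\max\{s,s_*\}$. Let $h^*$ be given by Lemma \ref{L:B}. It belongs to $H^{2k}(\SSM)$, it is as close to $f$ in $H^1$ as we wish, and its only zero is $y=0$, where $(h^*)''=2$.

{\it Step $2$.} We construct the solutions. Take $T$ from Proposition \ref{P:3}, denote the solutions there by $h_{\mu,\beta}$, and set
\[I:=[1-\eta/2,\,1+\eta/2].\]
For fixed $\mu$, the function
\[\beta\longmapsto\frac{\sqrt{h_{\mu,\beta}(0,T)}}{T^k+\mu}\]
is continuous by Theorem \ref{thm1} (i). By \eqref{final}, its value is at most $1-\eta/2$ for $\beta=1-\eta$ and at least $1+\eta/2$ for $\beta=1+\eta$. Given $\sigma\in I$, we can therefore choose $\beta=\beta(\mu,\sigma)$ such that
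\[h_{\mu,\beta}(0,T)=\sigma^2(T^k+\mu)^2.\]

Now let $\mu\downarrow0$. By Lemma \ref{L:B} (iii), the initial values $h_{\mu,\beta}(\cdot,0)$ converge in $H^{2k}$ to $h^*$, whatever the value of $\sigma$. By \eqref{final}, $h_{\mu,\beta}\ge ct^{2k}$. Theorem \ref{thm1} (ii) then provides a sequence $\mu_n\downarrow0$ along which the solutions converge in $C^\infty(\SSM\times[t_0,T])$ for every $t_0>0$. The second estimate in \eqref{final} shows that they also converge in $C([0,T],H^1(\SSM))$. The limit $h^\sigma$ solves \eqref{mov} for $t>0$ and satisfies
\[h^\sigma(\cdot,0)=h^*,\qquad h^\sigma(y,t)\asymp y^2+t^{2k},\qquad h^\sigma(0,T)=\sigma^2T^{2k}.\]
After returning to the coordinate $x=y-36t$, this proves (i) and (iii).

If $h^\sigma(t)=h^{\tilde\sigma}(t)$ for some $t\in(0,T]$, then the two solutions agree at time $T$, by uniqueness for positive data. Hence $\sigma=\tilde\sigma$, which proves (ii).

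{\it Step $3$.} We prove (iv). Let $h_n$ be the positive solutions of \eqref{thf} from Step 2 which converge to $h^\sigma$. Their initial values lie in $H^{2k}(\SSM)$, and $2k\ge s_*$. By Theorem \ref{thm1} (iii), there are numbers $\eps_n\downarrow0$ with the following property. For $\eps\le\eps_n$, the solution of \eqref{hs} with initial value $h_n(0)$ exists on $[0,T]$, is positive, and differs from $h_n$ by at most $1/n$ in $C([0,T],H^1(\SSM))$. For $\eps\in(\eps_{n+1},\eps_n]$, let $h_\eps$ be this solution. Then $h_\eps(0)\to h^*$ in $H^s(\SSM)$ and $h_\eps\to h^\sigma$ in $C([0,T],H^1(\SSM))$.
\end{proof}

\begin{small}
\begin{thebibliography}{99}

\bibitem{ABB} R. Almgren, A. Bertozzi, M. P. Brenner, Stable and unstable singularities in the unforced Hele-Shaw cell, {\em Phys. Fluids} {\bf 8} (1996), 1356--1370.

\bibitem{BBD} E. Beretta, M. Bertsch, R. Dal Passo, Nonnegative solutions of a fourth-order nonlinear degenerate parabolic equation, {\em Arch. Rational Mech. Anal.} {\bf 129} (1995), 175--200.

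\bibitem{BF} F. Bernis, A. Friedman, Higher order nonlinear degenerate parabolic equations, {\em J. Differential Equations} {\bf 83} (1990), 179--206.

\bibitem{BP} A. L. Bertozzi, M. Pugh, The lubrication approximation for thin viscous films: regularity and long-time behavior of weak solutions, {\em Comm. Pure Appl. Math.} {\bf 49} (1996), 85--123.

\bibitem{Bol} G. Bol, Invarianten linearer Differentialgleichungen, {\em Abh. Math. Sem. Univ. Hamburg} {\bf 16} (1949), 1--28.

\bibitem{CDG} P. Constantin, T. F. Dupont, R. E. Goldstein, L. P. Kadanoff, M. J. Shelley, S.-M. Zhou, Droplet breakup in a model of the Hele-Shaw cell, {\em Phys. Rev. E} {\bf 47} (1993), 4169--4181.

\bibitem{CENV} P. Constantin, T. Elgindi, H. Nguyen, V. Vicol, On singularity formation in a Hele-Shaw model, {\em Comm. Math. Phys.} {\bf 363} (2018), 139--171.

\bibitem{DGKZ} T. F. Dupont, R. E. Goldstein, L. P. Kadanoff, S.-M. Zhou, Finite-time singularity formation in Hele-Shaw systems, {\em Phys. Rev. E} {\bf 47} (1993), 4182--4196.

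\bibitem{GKO} L. Giacomelli, H. Kn\"upfer, F. Otto, Smooth zero-contact-angle solutions to a thin-film equation around the steady state, {\em J. Differential Equations} {\bf 245} (2008), 1454--1506.

\bibitem{GO} L. Giacomelli, F. Otto, Rigorous lubrication approximation, {\em Interfaces Free Bound.} {\bf 5} (2003), 483--529.

\bibitem{Gnann} M. V. Gnann, Well-posedness and self-similar asymptotics for a thin-film equation, {\em SIAM J. Math. Anal.} {\bf 47} (2015), 2868--2902.

\bibitem{John} D. John, On uniqueness of weak solutions for the thin-film equation, {\em J. Differential Equations} {\bf 259} (2015), 4122--4171.

\bibitem{KM} H. Kn\"upfer, N. Masmoudi, Darcy's flow with prescribed contact angle: well-posedness and lubrication approximation, {\em Arch. Ration. Mech. Anal.} {\bf 218} (2015), 589--646.

\bibitem{Lun} A. Lunardi, {\em Analytic Semigroups and Optimal Regularity in Parabolic Problems}, Birkh\"auser, Basel, 1995.

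\bibitem{MMT} M. Majdoub, N. Masmoudi, S. Tayachi, Uniqueness for the thin-film equation with a Dirac mass as initial data, {\em Proc. Amer. Math. Soc.} {\bf 146} (2018), 2623--2635.

\bibitem{MP} B.-V. Matioc, G. Prokert, Hele-Shaw flow in thin threads: a rigorous limit result, {\em Interfaces Free Bound.} {\bf 14} (2012), 205--230; arXiv:1207.3089.

\bibitem{Otto} F. Otto, Lubrication approximation with prescribed nonzero contact angle, {\em Comm. Partial Differential Equations} {\bf 23} (1998), 2077--2164.

\bibitem{Seis} C. Seis, The thin-film equation close to self-similarity, {\em Anal. PDE} {\bf 11} (2018), 1303--1342.

\bibitem{Rup} {\em Finite-time rupture for the thin-film equation for $0<n<1$}, preprint, arXiv:2612.11577 (2026).

\end{thebibliography}
\end{small}
\end{document}
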